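\documentclass[12pt]{amsart}
\usepackage{times,amssymb}
\numberwithin{equation}{section}

\newcommand{\de}{\partial}
\newcommand{\debar}{\overline{\partial}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Hr}{\mathbb H}
\newcommand{\Co}{\mathcal C}
\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\def\Re{{\sf Re}\,}
\def\Im{{\sf Im}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Biholomorphic maps of $C^2$ domains]{Valiron's renormalization and biholomorphic maps of domains with $C^2$ boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

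\begin{abstract}
Let $F$ be a biholomorphic map between two bounded domains of $\C^N$, $N\geq2$, with boundaries of class $C^2$. We prove that if one of the domains is strongly pseudoconvex, then so is the other. This answers questions of Forn{\ae}ss and Wold and of Zimmer. We also prove that $F$ extends to a diffeomorphism of class $C^{1,1/2}$ between the closures, and that the exponent $1/2$ is sharp. The method is to renormalize, in the manner of Valiron, the local semigroups obtained by pulling back inward translations through $F$. It yields versions in several variables of the theorems of Lindel\"of and Kellogg on conformal maps.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The one-dimensional case}

Let $F$ map the unit disc conformally onto a Jordan domain with $C^1$ boundary. A theorem of Lindel\"of says that $\arg F'$ is continuous up to the circle, where its values are dictated by the normal to the image curve. Thus $F$ is semi-conformal at each boundary point, although $|F'|$ may tend to $0$ or to $\infty$. If the normal is H\"older continuous, one can pass from $\arg F'$ to its harmonic conjugate. The outcome is the theorem of Kellogg and Warschawski: $F'$ has a H\"older continuous extension without zeros (see \cite[Ch.~3]{Po}).

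Semi-conformality is also the boundary regularity that comes with Valiron's construction in iteration theory \cite{Va}. There, the iterates of a hyperbolic self-map of $\Hr:=\{s\in\C:\Re s>0\}$ are divided by the real parts $x_n$ of one orbit. Bracci, Gentili and Poggi-Corradini \cite{BGP} carried this procedure over to the Siegel domain
\[
\Hr^N:=\{(u,w)\in\C\times\C^{N-1}:\Re u>\|w\|^2\}
\]
by means of the dilations $(u,w)\mapsto(u/x_n,w/\sqrt{x_n})$. The scale is read off from the dynamics, and compactness comes from the contraction of the Kobayashi distance, so that no boundary expansion of the map is needed. We shall apply this idea to a problem about biholomorphic maps.

\subsection{Biholomorphic maps in higher dimensions}

From now on $N\geq 2$ and $F:D\to D'$ is a biholomorphic map between bounded domains of $\C^N$. A boundary is of class $C^k$ if the domain has a defining function of that class.

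Suppose first that both domains are strongly pseudoconvex. If the boundaries are $C^\infty$, then $F$ is smooth up to the boundary, by Fefferman's theorem \cite{Fe}. For boundaries of class $C^m$ with $m>2$, Pinchuk and Khasanov \cite{PK} showed that $F$ loses essentially at most one derivative, and Khurumov \cite{Kh} reduced the loss to one half. In the limiting case $m=2$ the classical result is H\"older continuity with exponent $1/2$ (see \cite{He}). Sukhov \cite{Su} has studied this case and obtained H\"older exponents close to $1$. We know of no earlier result that gives even a Lipschitz bound.

If only $D$ is assumed strongly pseudoconvex, a more basic question comes first.

\begin{problem}\label{prob}
Suppose that $D$ and $D'$ have $C^2$ boundaries and that $D$ is strongly pseudoconvex. Must $D'$ be strongly pseudoconvex?
\end{problem}

Forn{\ae}ss and Wold \cite[Question 4.5]{FW} asked this when $D$ is the unit ball $\B^N$, and Zimmer \cite[Question 3]{Zi} asked it in general. Bell \cite{Be} had proved that the answer is yes for $C^\infty$ boundaries. Zimmer proved it when $D'$ is convex with $C^{2,\alpha}$ boundary, $\alpha>0$.

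A natural line of attack uses the squeezing function, a biholomorphic invariant which tends to $1$ at the boundary of a strongly pseudoconvex domain \cite{DGZ,DFW}. Converses to this statement were proved for convex domains \cite{Zi}, for domains of finite type in $\C^2$ \cite{JK}, for $h$-extendible points \cite{Ni}, and recently by Qin \cite{Qi} for smooth pseudoconvex domains. However, for $C^2$ boundaries the converse is false \cite{FW}. The limit of the squeezing function therefore cannot decide Problem~\ref{prob}.

We solve Problem~\ref{prob} and determine the boundary regularity of $F$.

\begin{maintheorem}
Let $F:D\to D'$ be a biholomorphic map between bounded domains of $\C^N$ with $C^2$ boundaries. If $D$ is strongly pseudoconvex, then
\begin{enumerate}
\item $D'$ is strongly pseudoconvex, and
\item $F$ and $F^{-1}$ extend to maps of class $C^{1,1/2}$ on $\overline D$ and $\overline{D'}$.
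\end{enumerate}
\end{maintheorem}

Part (1) is deduced from an analogue of Kellogg's theorem, in which $\de D'$ need not even have a Levi form. We write $\delta$ and $\delta'$ for the Euclidean distances to $\de D$ and $\de D'$.

\begin{theorem}\label{thm:kellogg}
Let $F:D\to D'$ be a biholomorphic map between bounded domains of $\C^N$. Suppose that $D$ is strongly pseudoconvex with $C^2$ boundary and that $\de D'$ is of class $C^{1,\alpha}$, $0<\alpha\leq1$. Then $F$ and $F^{-1}$ are H\"older continuous, $(\delta'\circ F)/\delta$ is bounded away from $0$ and $\infty$, and $\det dF$ extends to a H\"older continuous function without zeros on $\overline D$.
\end{theorem}

The dynamical system behind the proofs is the local semigroup
\[
z\longmapsto F^{-1}(F(z)+se),
\]
where the vector $e$ points into $D'$. Near a $C^1$ boundary point, the complex time $s$ may range over almost a half-plane. Hence the renormalized limits are semigroups of $\Hr^N$ indexed by all of $\Hr$, and these are very rigid. We show that only the translations $(u,w)\mapsto(u+s,w)$ occur. This is the counterpart of Lindel\"of's theorem, and it leads to a linear boundary value problem for the generator $(dF)^{-1}e$.

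Apart from \cite{BGP}, several ideas are borrowed. The charts are those of Pinchuk's scaling method \cite{Pi}. Vector fields that correspond to translations of a model domain are central in the work of Bedford and Pinchuk \cite{BP}. The comparison of contraction rates in the ball with the shape of the boundary is due to Zimmer \cite{Zi}. The use of record times is familiar from Karlsson \cite{Ka}. The last step is akin to the reflection arguments of \cite{NWY,PK}.

\subsection{An example}\label{ssec:example}

A shear shows that $1/2$ cannot be replaced by a larger exponent in the Main Theorem. Let $3/2<a<2$, let $D$ be the ball $\{(u,w)\in\C^2:2\Re u>|u|^2+|w|^2\}$, and put
\[
F(u,w):=(u,w+u^a).
\]
This map is not of class $C^{1,\beta}$ on $\overline D$ if $\beta>a-1$. We check that $D':=F(D)$ has $C^2$ boundary. Only the origin needs attention.

Near the origin, $D'$ lies in the set $W:=\{\Re u\geq|w|^2/4\}$. Choose a smooth function $\chi$ on $\C^2\setminus\{0\}$ which is invariant under the dilations $(u,w)\mapsto(Ru,\sqrt R\,w)$, equals $1$ on $W$, and vanishes near $\{u\in(-\infty,0]\}$. Then $q:=\chi\,\overline w\,u^a$ is homogeneous of degree $a+\frac12>2$ for these dilations. So $q$ is of class $C^2$, with zero $2$-jet at the origin. The $C^2$ function
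\[
2\Re u-|u|^2-|w|^2+2\Re q-|u|^{2a}
\]
equals $2\Re u-|u|^2-|w-u^a|^2$ on $W$, and is negative at the points outside $W$ that are close to $0$. It is therefore a local defining function for $D'$.

\medskip

Section~\ref{sec:prelim} sets up the renormalization, and Section~\ref{sec:proof} contains the proofs of both theorems. Some comments follow in Section~\ref{sec:remarks}. Two linear estimates which do not involve $F$ are proved in the Appendix.

\section{Preliminaries on renormalization}\label{sec:prelim}

Throughout, $D$ is a bounded strongly pseudoconvex domain with $C^2$ boundary. We write $D=\{\rho>0\}$, where $\rho$ is a $C^2$ defining function and $-\rho$ is strictly plurisubharmonic near $\overline D$. The Hermitian product $\la\cdot,\cdot\ra$ is linear in its first argument. The signs $\lesssim$ and $\asymp$ denote inequality and two-sided inequality up to positive constants. We often use the Hardy--Littlewood lemma: on a bounded $C^1$ domain, a function whose gradient is $O(\delta^{\gamma-1})$, $0<\gamma\leq1$, is H\"older continuous with exponent $\gamma$. Exponent $1$ always means Lipschitz.

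Put
\[
\rho_0(u,w):=\Re u-\|w\|^2,\qquad o:=(1,0),\qquad \Lambda_R(u,w):=(Ru,\sqrt R\,w).
\]
Let $K\subset\Hr^N$ be the closed Euclidean ball of center $o$ and radius $1/10$.

For $\xi\in\de D$ let $v_\xi:=\nabla\rho(\xi)/\|\nabla\rho(\xi)\|^2$. Choose a linear isomorphism $L_\xi$ from $\C^{N-1}$ onto the complex tangent space at $\xi$ which pulls the Levi form of $-\rho$ back to $\|w\|^2$. Then
\[
\rho(\xi+L_\xi w)=-\|w\|^2-\Re Q_\xi(w)+o(\|w\|^2)
\]
for a holomorphic quadratic form $Q_\xi$. For $t>0$ define
\[
A_{\xi,t}(u,w):=\xi+t\,(u+Q_\xi(w))\,v_\xi+\sqrt t\,L_\xi w .
\]
This is an automorphism of $\C^N$ with constant Jacobian, and $A_{\xi,Rt}=A_{\xi,t}\circ\Lambda_R$. Each $z\in D$ close to $\de D$ equals $A_{\xi,t}(o)$, where $\xi$ is the nearest boundary point and $t\asymp\delta(z)$. By Taylor's formula,
\begin{equation}\label{eq:conv}
\rho_{\xi,t}:=\frac{\rho\circ A_{\xi,t}}{t}\longrightarrow\rho_0\qquad(t\to0)
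\end{equation}
in the $C^2$ norm on compact subsets of $\C^N$, uniformly in $\xi$.

We give $D$ the continuous Hermitian metric $|\cdot|_z$ whose matrix is the complex Hessian of $-\log\rho$. It satisfies $|v|_z\lesssim\|v\|/\delta(z)$, and its determinant is comparable to $\delta^{-N-1}$. By \eqref{eq:conv}, its pull-back under $A_{\xi,t}$ converges locally uniformly to the metric of $\Hr^N$ defined by $-\log\rho_0$. The latter is the Kobayashi metric of $\Hr^N$, so holomorphic self-maps do not expand it.

A sequence of maps is {\sl eventually defined} on a domain $M$ if each relatively compact open subset of $M$ lies in the domains of all but finitely many of them. The next lemma is the standard compactness property of scaling \cite{Pi}.

\begin{lemma}\label{lem:normal}
Let $A_j=A_{\xi_j,t_j}$ with $t_j\to0$. Let $g_j$ be holomorphic maps with values in $D$, eventually defined on a domain $M$. Suppose that $A_j^{-1}(g_j(y_0))$ stays in a compact subset of $\Hr^N$ for some $y_0\in M$. Then a subsequence of $A_j^{-1}\circ g_j$ converges locally uniformly to a holomorphic map $M\to\Hr^N$.
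\end{lemma}

\begin{proof}
We may assume that $\xi_j\to\xi$ and $g_j\to g$. The plurisubharmonic function $-\rho\circ g$ attains its maximum $0$ at $y_0$, so it is constant. Strict plurisubharmonicity gives $g\equiv\xi$.

On a fixed neighborhood of $0$ we have $\rho\circ A_{\xi_j,1}\leq\Re u+C|u|^2-\|w\|^2/2$. Write $A_j^{-1}\circ g_j=(u_j,w_j)$. It follows that, on each compact subset of $M$ and for large $j$,
\[
\Re\frac{u_j}{1+Ct_ju_j}=\frac{\Re u_j+Ct_j|u_j|^2}{|1+Ct_ju_j|^2}>\frac{\|w_j\|^2}{4}.
\]
The domain $\{\Re u>\|w\|^2/4\}$ is biholomorphic to $\B^N$. Hence a subsequence of $(u_j/(1+Ct_ju_j),w_j)$ converges, and $(u_j,w_j)$ has the same limit. By \eqref{eq:conv} the limit takes values in $\overline{\Hr^N}$. By the maximum principle it takes values in $\Hr^N$.
\end{proof}

Arguing by contradiction with $g_j(0)=A_j(o)$, we obtain a Schwarz lemma:
\begin{equation}\label{eq:schwarz}
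|dg_0(v)|_{g(0)}\lesssim\|v\|\qquad\text{for all holomorphic }g:\B^N\to D.
\end{equation}

We now describe the semigroups that will arise as limits. Holomorphic vector fields are identified with maps into $\C^N$, and $\de_u$ is the constant field $(1,0)$. Let $\g$ be the real Lie algebra of the generators of one-parameter groups of automorphisms of $\Hr^N$. Its structure is classical (see \cite{KMO}). It is finite-dimensional, and
\begin{equation}\label{eq:grading}
\g=\g_{-2}\oplus\dots\oplus\g_2,\qquad \Lambda_R^*=R^{k/2}\ \text{ on }\g_k,\qquad \g_{-2}=i\R\,\de_u .
\end{equation}
The generators of the groups that fix $\infty$ are the fields
\begin{equation}\label{eq:affine}
\big(i\lambda+2\la w,b\ra+2cu,\ b+cw-iSw\big),
\end{equation}
where $\lambda,c\in\R$, $b\in\C^{N-1}$, and $S$ is a Hermitian matrix.

\begin{definition}
A holomorphic vector field $X$ on $\Hr^N$ belongs to the class $\Co$ if there is a holomorphic map $\Hr^N\times\Hr\ni(x,s)\mapsto\Phi_s(x)\in\Hr^N$ which agrees with the local complex flow of $X$ when $s$ is small, locally uniformly in $x$.
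\end{definition}

\begin{lemma}\label{lem:cone}
If $X\in\Co$, then $iX\in\g$. If moreover $X\neq0$ and $x\in\Hr^N$, then, as $s\to+\infty$, either $|\det d\Phi_s(x)|$ decays exponentially or $\|d\Phi_s(x)\|=O(s^{-1/2})$. Here the determinant and the norm are computed in the Kobayashi metric.
\end{lemma}

\begin{proof}
Let $y\in\R$ be small and let $s\to iy$ in $\Hr$. Near $o$ the maps $\Phi_s$ converge to the local flow at time $iy$. By Vitali's theorem they converge on $\Hr^N$ to a self-map $\Phi_{iy}$. For small $y,y'$ the identity $\Phi_{iy}\circ\Phi_{iy'}=\Phi_{i(y+y')}$ holds near $o$, hence everywhere. Thus the $\Phi_{iy}$ form a local one-parameter group of automorphisms, and $iX\in\g$.

In the ball model this group has a common fixed point in $\overline{\B^N}$. Suppose that the point is interior, and move it to the origin. Then $X(x)=-Sx$ with $S$ Hermitian and nonzero. Since $e^{-sS}$ preserves the ball for $s>0$, we have $S\geq0$. Hence $\|\Phi_s(x)\|\leq\|x\|$, and the Jacobian in the Kobayashi metric is at most $e^{-s\operatorname{tr}S}$.

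Otherwise we move the fixed point to $\infty$ in $\Hr^N$, so that $iX$ has the form \eqref{eq:affine}. The derivative of $\rho_0$ along the real flow of $X$ is then
\[
\lambda+4\Im\la w,b\ra+2c\,\Im u+2\la Sw,w\ra .
\]
It is nonnegative on $\de\Hr^N$, and therefore everywhere, since it does not involve $\Re u$. Consequently $c=0$, $S\geq0$, and $\rho_0$ is nondecreasing along orbits. If $S\neq0$, the Jacobian in the Kobayashi metric is again at most $e^{-s\operatorname{tr}S}$. If $S=0$, then $b=0$ and $\Phi_s(u,w)=(u+\lambda s,w)$ with $\lambda>0$. In this case the coefficients of the metric at $\Phi_s(x)$ are $O(1/s)$.
\end{proof}

\section{The proof of the Main Theorem}\label{sec:proof}

Let $F:D\to D'$ be biholomorphic, with inverse $G$. Until further notice we only assume that $D'$ is bounded and has $C^1$ boundary. Let $\nu(p)$ be the inner unit normal at $p\in\de D'$.

We use two elementary properties of $C^1$ boundaries. First, if $L$ is a compact set of vectors $v$ with $\Re\la v,\nu(p)\ra>0$, then there is $\eta>0$ such that
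\begin{equation}\label{eq:inward}
\zeta+\tau v\in D'\qquad\text{for }\zeta\in\overline{D'},\ \|\zeta-p\|\leq\eta,\ v\in L,\ 0<\tau\leq\eta .
\end{equation}
Second, for a fixed such $v$, every $\zeta\in D'$ close to $p$ can be written as
\begin{equation}\label{eq:foot}
\zeta=q+\tau v,\qquad q\in\de D',\quad\tau\asymp\delta'(\zeta).
\end{equation}

For $\zeta=F(z)$, regard $dF_z$ as a map from $(\C^N,|\cdot|_z)$ to Euclidean space. Let $\omega(\zeta)$ be its norm and $V(\zeta)$ the modulus of its determinant. Both are continuous functions on $D'$. They are bounded, by the Cauchy estimates for $F\circ A_{\xi,t}$. Applying \eqref{eq:schwarz} to $G$ on the ball of center $\zeta$ and radius $\delta'(\zeta)$, we get
\begin{equation}\label{eq:lower}
\|dF_z(v)\|\gtrsim\delta'(\zeta)\,|v|_z,\qquad V(\zeta)\gtrsim\delta'(\zeta)^N .
\end{equation}

We also need a weak form of Hopf's lemma:
\begin{equation}\label{eq:hopf}
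\delta'(F(z))\lesssim\delta(z)^{3/4}.
\end{equation}
To see this, fix $p\in\de D'$ and let $q\in\de D'$ be close to $p$. By \eqref{eq:inward}, the function $s\mapsto\rho(G(q+s\nu(p)))$ is positive and superharmonic on a sector $\{0<|s|\leq\eta,\ |\arg s|\leq3\pi/8\}$. On the circular arc it is bounded below by some $c>0$ independent of $q$. So it dominates $c\,\Re(s/\eta)^{4/3}$, which vanishes on the two sides. Now \eqref{eq:hopf} follows from \eqref{eq:foot} and the compactness of $\de D'$.

The following lemma is our version of Valiron's construction.

\begin{lemma}\label{lem:valiron}
Let $A_j=A_{\xi_j,t_j}$ with $t_j\to0$, and suppose that $\psi_j:=F\circ A_j$ converges on $\Hr^N$ to a constant $p\in\de D'$. Let $e\in\C^N$ be such that $\la e,\nu(p)\ra$ is real and positive, and let $c_j>0$ tend to $0$. Put
\[
X_j:=c_j(d\psi_j)^{-1}e,\qquad \Phi^j_s(x):=\psi_j^{-1}\big(\psi_j(x)+c_jse\big).
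\]
\begin{enumerate}
\item If $\Phi^j_{s_0}(o)$ stays in a compact subset of $\Hr^N$ for some $s_0>0$, then a subsequence of $\Phi^j$ converges locally uniformly to a holomorphic map $\Phi:\Hr^N\times\Hr\to\Hr^N$.
\item If in addition $\det d\Phi_{s_0}(o)\neq0$, then along this subsequence $X_j$ converges locally uniformly on $\Hr^N$ to a field $X\in\Co$, whose flow is $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:inward} the maps $\Phi^j$ are eventually defined on $\Hr^N\times\Hr$. So (1) follows from Lemma~\ref{lem:normal}.

The functions $\det d\Phi^j_s(x)$ have no zeros. Under the hypothesis of (2), Hurwitz's theorem shows that their limit has no zeros. Differentiation gives $\de_s\Phi^j_s=d\Phi^j_s(X_j)$, and therefore $X_j$ converges to $X:=(d\Phi_s)^{-1}\de_s\Phi_s$. For small $s$, the map $\Phi^j_s$ is the local flow of $X_j$. These local flows converge to that of $X$.
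\end{proof}

We record a simple consequence of the fact that $\psi_j$ carries $X_j$ to a constant field. Let $\|\cdot\|_K$ be the supremum norm on $K$. If $\|X_j\|_K\leq M$ and $\|x-o\|\leq1/20$, then the flow of $X_j$ starting at $x$ stays in $K$ for all complex times $|s|<1/(20M)$. Hence
\begin{equation}\label{eq:flow}
\psi_j(x)+c_jse\in D'\quad\text{and}\quad\|\Phi^j_s(x)-x\|\leq M|s|\qquad\text{for }|s|<\frac1{20M}.
\end{equation}
This uses no convergence assumption.

The first application is the continuity of $F$. The difficulty is that $\de D'$ might a priori contain analytic discs.

\begin{proposition}\label{prop:holder}
The map $F$ extends to $\overline D$ and is H\"older continuous with exponent $3/16$.
\end{proposition}

\begin{proof}
It suffices to prove that $\omega\lesssim(\delta')^{1/4}$. Indeed, by \eqref{eq:hopf} the Euclidean norm of $dF$ is then $O(\delta^{3/16-1})$.

Let $\Sigma$ be the set of points of $\de D'$ in every neighborhood of which $\omega/(\delta')^{1/4}$ is unbounded. This set is compact. Suppose that it is not empty, choose $p\in\Sigma$ of maximal Euclidean norm, and put $e:=\nu(p)$.

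Let $E:=\omega^{8N}V$. By \eqref{eq:lower},
\[
E/(\delta')^{3N}\gtrsim\big(\omega/(\delta')^{1/4}\big)^{8N}.
\]
So there are $q_j\in\de D'$ and $\tau_j>0$ with $q_j\to p$, $\tau_j\to0$ and $E(q_j+\tau_je)/\tau_j^{3N}\to\infty$. Take $\eta$ as in \eqref{eq:inward} for $L=\{e\}$. Let $c_j$ be a point of $[\tau_j,\eta]$ at which $\tau\mapsto E(q_j+\tau e)/\tau^{3N}$ is maximal. Since $E$ is bounded, $c_j\to0$. The points $\zeta_j:=q_j+c_je$ tend to $p$, and for each $s>0$ and all large $j$,
\begin{equation}\label{eq:record}
E(\zeta_j+c_jse)\leq(1+s)^{3N}E(\zeta_j).
\end{equation}

Write $G(\zeta_j)=A_j(o)$ and $\psi_j=F\circ A_j$. Along a subsequence, $\psi_j$ converges to a holomorphic map $\psi$ on $\Hr^N$ with $\psi(o)=p$. Since $F$ is proper, $\psi$ takes values in $\de D'$. If $d\psi(x)\neq0$, then $\omega(\psi_j(x))$ is bounded away from $0$, and so $\psi(x)\in\Sigma$. If $\psi$ were nonconstant, such points $x$ would be dense, and we would have $\psi(\Hr^N)\subset\Sigma$. Then $\|\psi\|$ would be maximal at $o$, which is impossible for a nonconstant holomorphic map. Hence $\psi\equiv p$.

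The maps $s\mapsto G(\zeta_j+c_jse)$ are eventually defined on $\{\Re s>-1\}$, and they send $0$ to $A_j(o)$. By Lemma~\ref{lem:normal}, after passing to a subsequence, $\Phi^j_1(o)$ converges in $\Hr^N$. So Lemma~\ref{lem:valiron}(1) provides a limit $\Phi$.

We have $d\psi_j(o)=d\psi_j(\Phi^j_s(o))\circ d\Phi^j_s(o)$. Computing norms and determinants in the pulled-back metrics, we find
\[
E(\zeta_j)\leq E(\zeta_j+c_jse)\,\|d\Phi^j_s(o)\|^{8N}\,|\det d\Phi^j_s(o)|.
\]
By \eqref{eq:record}, the limit satisfies, in the Kobayashi metric,
\begin{equation}\label{eq:slow}
\|d\Phi_s(o)\|^{8N}\,|\det d\Phi_s(o)|\geq(1+s)^{-3N}\qquad(s>0).
\end{equation}
In particular Lemma~\ref{lem:valiron}(2) applies, and $X_j\to X\in\Co$.

Both factors on the left of \eqref{eq:slow} are at most $1$. If $X\neq0$, their product is $O(s^{-4N})$ by Lemma~\ref{lem:cone}, which contradicts \eqref{eq:slow}. If $X=0$, then for large $j$ we may take $s=-1$ in \eqref{eq:flow}. This gives $q_j\in D'$, again a contradiction. Thus $\Sigma$ is empty.
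\end{proof}

For $e\in\C^N$ define a holomorphic vector field on $D$, and its normal component, by
\[
Z_e(z):=(dF_z)^{-1}e,\qquad m_e(z):=2\,\de\rho_z(Z_e(z)).
\]
Both depend $\C$-linearly on $e$. The next statement is the analogue of Lindel\"of's theorem.

\begin{proposition}\label{prop:lindelof}
Let $\xi_0\in\de D$ and $p=F(\xi_0)$, and suppose that $\la e,\nu(p)\ra\neq0$. Then, on $D$ near $\xi_0$,
\begin{equation}\label{eq:size}
|m_e|\asymp\frac{\delta}{\delta'\circ F},\qquad\|Z_e\|\lesssim\delta^{-1/2}|m_e|,
\end{equation}
and
\begin{equation}\label{eq:arg}
\lim_{z\to\xi_0}\frac{m_e(z)}{|m_e(z)|}=\frac{\la e,\nu(p)\ra}{|\la e,\nu(p)\ra|}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\la e,\nu(p)\ra=1$. For $(\xi,t)$ close to $(\xi_0,0)$ put
\[
z:=A_{\xi,t}(o),\qquad Z_{\xi,t}:=A_{\xi,t}^*Z_e,\qquad n_{\xi,t}:=\|Z_{\xi,t}\|_K .
\]
By \eqref{eq:flow}, $F(z)+se\in D'$ for $|s|<1/(20n_{\xi,t})$. So \eqref{eq:foot} and \eqref{eq:hopf} give
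\begin{equation}\label{eq:nlarge}
n_{\xi,t}\gtrsim1/\delta'(F(z))\gtrsim t^{-3/4}.
\end{equation}
We claim that
\begin{equation}\label{eq:limit}
Z_{\xi,t}/n_{\xi,t}\longrightarrow\de_u\qquad\text{as }(\xi,t)\to(\xi_0,0).
\end{equation}

Let $(\xi_j,t_j)\to(\xi_0,0)$. By Proposition~\ref{prop:holder}, $\psi_j\to p$. Take $c_j:=1/n_{\xi_j,t_j}$, which tends to $0$. By \eqref{eq:flow} with $M=1$ and the Cauchy estimates, both hypotheses of Lemma~\ref{lem:valiron} hold for a small $s_0>0$. Hence:
\begin{itemize}
\item[$(*)$] every such sequence has a subsequence along which $Z_{\xi,t}/n_{\xi,t}$ converges locally uniformly on $\Hr^N$ to some $X\in\Co\subset i\g$ with $\|X\|_K=1$.
\end{itemize}

Consider the seminorm $[Y]:=\inf_{\lambda\in\R}\|Y-\lambda\de_u\|_K$. It is a norm on the finite-dimensional space $i(\g_{-1}\oplus\dots\oplus\g_2)$. By \eqref{eq:grading} there is $C_0$ such that, for $X\in i\g$ and $R\geq1$,
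\[
[\Lambda_R^*X]\geq C_0^{-1}R^{-1/2}[X],\qquad
\|\Lambda_R^*X\|_K\leq C_0\big(R^{-1}\|X\|_K+[\Lambda_R^*X]\big).
\]
Fix $R>1$ so large that $C_0^2R^{-1/2}\leq1/4$ and $C_0^{-1}R^{-1/2}\geq2R^{-2/3}$. Let $0<\varepsilon\leq1/(4C_0)$. Then every $X\in i\g$ with $[X]\geq\varepsilon\|X\|_K$ satisfies
\[
[\Lambda_R^*X]\geq2\varepsilon\|\Lambda_R^*X\|_K,\qquad[\Lambda_R^*X]\geq2R^{-2/3}[X].
\]
Recall that $Z_{\xi,Rt}=\Lambda_R^*Z_{\xi,t}$. By $(*)$, if $\eta>0$ is small enough, then for $\|\xi-\xi_0\|<\eta$ and $t<\eta$ we have the implication
\[
[Z_{\xi,t}]\geq\varepsilon n_{\xi,t}\ \Longrightarrow\
[Z_{\xi,Rt}]\geq\varepsilon n_{\xi,Rt}\ \text{ and }\ [Z_{\xi,Rt}]\geq R^{-2/3}[Z_{\xi,t}].
\]
Suppose that the inequality on the left holds at $(\xi,t)$. Apply the implication $k$ times, where $\eta\leq R^kt<R\eta$. The numbers $n_{\xi,t'}$ are uniformly bounded for $\eta\leq t'\leq R\eta$, so
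\[
n_{\xi,t}\leq\varepsilon^{-1}R^{2k/3}\,n_{\xi,R^kt}\leq C_\varepsilon\,t^{-2/3}.
\]
For small $t$ this contradicts \eqref{eq:nlarge}. Since $\varepsilon$ was arbitrary, every limit in $(*)$ is $\pm\de_u$. As $-\de_u\notin\Co$, the claim \eqref{eq:limit} follows.

By \eqref{eq:conv} and \eqref{eq:limit},
\[
m_e(z)=2t\,(\de\rho_{\xi,t})_o(Z_{\xi,t}(o))=t\,n_{\xi,t}\,(1+o(1)).
\]
This proves \eqref{eq:arg}. It also proves the second estimate in \eqref{eq:size}, because $\|Z_e(z)\|\lesssim\sqrt t\,n_{\xi,t}$. Finally, \eqref{eq:limit} and \eqref{eq:lower} give $n_{\xi,t}\asymp|Z_e(z)|_z\lesssim1/\delta'(F(z))$. Together with \eqref{eq:nlarge}, this is the first estimate in \eqref{eq:size}.
\end{proof}

The function $\log m_e$ is close to being holomorphic, and we now know the boundary values of its imaginary part. This turns the qualitative information into estimates. We write $\nabla^2$ for the array of second derivatives, $\dv Z:=\sum_k\de Z_k/\de z_k$, and
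\[
\Delta^2_hf(z):=f(z+h)+f(z-h)-2f(z).
\]

\begin{proposition}\label{prop:gain}
Let $0<\gamma\leq1$, and suppose that $\nu\circ F$ is H\"older continuous on $\de D$ with exponent $\gamma$. If $\gamma>1/2$, suppose also that $\|(dF)^{-1}\|\lesssim\delta^{\gamma-1}$. Then $\delta'\circ F\asymp\delta$ and, for every $e\in\C^N$,
\[
\|Z_e\|\lesssim\delta^{-1/2},\qquad
\|\nabla^2Z_e\|\lesssim\delta^{\gamma-5/2},\qquad
\|\nabla^2\dv Z_e\|\lesssim\delta^{\gamma-3}.
\]
All norms in this statement are Euclidean.
\end{proposition}

\begin{proof}
It is enough to work near a point $\xi_0\in\de D$. By linearity we may assume that $\Re\la e,\nu(F(\xi_0))\ra>0$. We drop the index $e$.

Apply \eqref{eq:arg} at all boundary points near $\xi_0$. We find a ball $U$ centered at $\xi_0$ such that $\Re m>0$ on $D\cap U$, and such that the imaginary part of $g:=\log m$ extends continuously to $\overline D\cap U$. Its boundary values $\arg\la e,\nu\circ F\ra$ are H\"older continuous with exponent $\gamma$. Since $\rho$ is $C^2$ and $Z$ is holomorphic, $g$ is $C^1$ and, by \eqref{eq:size},
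\[
\|\debar g\|\lesssim\|Z\|/|m|\lesssim\delta^{-1/2}.
\]
So Lemma~\ref{lem:kellogg} of the Appendix applies with exponent $\min(\gamma,1/2)$, and $g$ is bounded near $\xi_0$. Thus $|m|\asymp1$, and \eqref{eq:size} gives $\delta'\circ F\asymp\delta$ and $\|Z\|\lesssim\delta^{-1/2}$.

For every value of $\gamma$ we now have $\|Z\|\lesssim\delta^{\gamma-1}$ and $\|\debar g\|\lesssim\delta^{\gamma-1}$. Hence Lemma~\ref{lem:kellogg} applies with exponent $\gamma$. Let $y\in D$ be near $\xi_0$, let $\|h\|\leq\delta(y)/2$, and put $a_\pm:=g(y\pm h)-g(y)$. Then
\[
\Delta_h^2m(y)=m(y)\big(a_++a_-+O(|a_+|^2+|a_-|^2)\big)=O(\delta(y)^\gamma).
\]
Since $\de\rho$ is Lipschitz, it follows that
\[
2\,\de\rho_y\big(\Delta^2_hZ(y)\big)=\Delta^2_hm(y)+O\big(\|h\|\,\delta(y)^{\gamma-1}\big)=O(\delta(y)^\gamma).
\]

Let $z=A_{\xi,t}(o)$ be close to $\xi_0$. On $A_{\xi,t}(K)$ we have $\delta\asymp t$. So, for a small constant $c$ and all $\|h\|\leq ct$, we may apply Lemma~\ref{lem:component} of the Appendix to the holomorphic field $\Delta_h^2Z$. We get
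\[
\|\Delta^2_hZ(z)\|\lesssim t^{\gamma-1/2},\qquad|\Delta^2_h\dv Z(z)|\lesssim t^{\gamma-1}.
\]
These second differences are holomorphic in $h$. Their Hessians at $h=0$ are twice those of $Z$ and $\dv Z$ at $z$. The Cauchy estimates on the ball $\|h\|\leq ct$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kellogg}]
By Proposition~\ref{prop:holder}, $F$ is H\"older continuous, and Proposition~\ref{prop:gain} applies with $\gamma=3\alpha/16$. Hence $\delta'\circ F\asymp\delta$ and $\|dG\|\lesssim(\delta')^{-1/2}$. In particular $G$ is H\"older continuous with exponent $1/2$.

Integrating twice along the normals of $D$, we get $|\dv Z_e|\lesssim\delta^{\gamma-1}$. Let $J:=\det dG$, and let $\de_e$ denote the derivative in the direction $e$. Differentiating the identity $Z_e\circ G=\de_eG$ and taking traces gives
\[
(\dv Z_e)\circ G=\operatorname{tr}\big((\de_e\,dG)(dG)^{-1}\big)=\frac{\de_eJ}{J}.
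\]
Thus $\|\nabla J\|/|J|\lesssim(\delta')^{\gamma-1}$. By the Hardy--Littlewood lemma, $\log|J|$ is bounded, and then $J$ is H\"older continuous. Since $\det dF=1/(J\circ F)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
(1) By Theorem~\ref{thm:kellogg},
\begin{equation}\label{eq:volume}
V(F(z))\asymp|\det dF_z|\,\delta(z)^{(N+1)/2}\asymp\delta'(F(z))^{(N+1)/2}.
\end{equation}
Let $p\in\de D'$. After an affine change of coordinates and a quadratic shear, both with constant Jacobian, we have $p=0$, and $D'$ is given near $0$ by
\[
\Re u>\sum_{k=1}^{N-1}\lambda_k|w_k|^2+O\big(|u|^2+|u|\,\|w\|\big)+o(\|w\|^2).
\]
Suppose that $\lambda_1\leq0$. Fix $c>0$ with $c^2\sum_k|\lambda_k|\leq1/4$. For any $M>0$, the polydisc
\[
|u-t|<t/2,\qquad|w_1|<M\sqrt t,\qquad|w_k|<c\sqrt t\quad(k\geq2)
\]
lies in $D'$ once $t$ is small enough. So there is a holomorphic map $f:\B^N\to D'$ with
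\[
\delta'(f(0))\asymp t,\qquad|\det df_0|\gtrsim Mt^{(N+1)/2},
\]
where the constants do not depend on $M$. On the other hand, \eqref{eq:schwarz} applied to $G\circ f$ gives $|\det df_0|\lesssim V(f(0))$. For large $M$ this contradicts \eqref{eq:volume}. Hence all the $\lambda_k$ are positive.

(2) By (1), the roles of $F$ and $G$ can now be exchanged. Moreover, the unit normals of both boundaries are Lipschitz. The proof of Theorem~\ref{thm:kellogg} shows that $G$, and hence also $F$, is H\"older continuous with exponent $1/2$. We apply Proposition~\ref{prop:gain} three more times, each time to both maps, and integrate along normals.

With $\gamma=1/2$ we get $\|\nabla^2Z_e\|\lesssim\delta^{-2}$. Thus $\|(dF)^{-1}\|\lesssim1+|\log\delta|\lesssim\delta^{-1/4}$. So $G$, and likewise $F$, is H\"older continuous with exponent $3/4$.

With $\gamma=3/4$ we get $\|\nabla^2Z_e\|\lesssim\delta^{-7/4}$. Thus $(dF)^{-1}$ is bounded. So $G$, and likewise $F$, is Lipschitz.

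With $\gamma=1$ we get $\|\nabla^2Z_e\|\lesssim\delta^{-3/2}$, and so $\|\nabla Z_e\|\lesssim\delta^{-1/2}$. Hence $(dF)^{-1}$ is H\"older continuous with exponent $1/2$. The same is then true of $dG=(dF)^{-1}\circ G$ and, by symmetry, of $dF$.
\end{proof}

\section{Further remarks and open questions}\label{sec:remarks}

{\bf 1.} The boundedness of $D'$ cannot be dropped. The map $(u,w)\mapsto(u,uw)$ takes the domain $\{\Re u>|u|^2\|w\|^2\}$ biholomorphically onto $\Hr^N$. The boundary of this domain is a real-analytic hypersurface which contains the hyperplane $\{u=0\}$.

{\bf 2.} The domain of Forn{\ae}ss and Wold \cite{FW} has $C^2$ boundary, is not strongly pseudoconvex, and has a squeezing function that tends to $1$ at the boundary. By the Main Theorem, it is not biholomorphic to any bounded strongly pseudoconvex domain with $C^2$ boundary.

{\bf 3.} The proof of part (1) is pointwise. Under the hypotheses of Theorem~\ref{thm:kellogg}, every point near which $\de D'$ is of class $C^2$ is a point of strong pseudoconvexity.

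{\bf 4.} In one variable it is enough for the normal to be Dini continuous \cite[Ch.~3]{Po}. We do not know whether this suffices for the two-sided bounds in Theorem~\ref{thm:kellogg}. Nor do we know whether part (1) of the Main Theorem holds for proper holomorphic maps. In that case the fields $Z_e$ could a priori have poles.

\section{Appendix: two linear estimates}

We keep the notation of Section~\ref{sec:prelim}. Fix a smooth radial function $\chi\geq0$ of integral $1$, with compact support in $\B^N$, and put $\chi_r(z):=r^{-2N}\chi(z/r)$.

The first lemma is a variant of the classical estimates for conjugate harmonic functions. It is stated with second differences in order to include the case $\gamma=1$.

\begin{lemma}\label{lem:kellogg}
Let $0<\gamma\leq1$ and let $U$ be a ball centered at $\xi_0\in\de D$. Let $g\in C^1(D\cap U)$ satisfy $\|\debar g\|\lesssim\delta^{\gamma-1}$. Suppose that $\Im g$ extends continuously to $\overline D\cap U$ and is H\"older continuous with exponent $\gamma$ on $\de D\cap U$. Then $g$ is bounded near $\xi_0$. Moreover, for $z\in D$ near $\xi_0$ and $\|h\|\leq\delta(z)/2$,
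\[
|g(z+h)-g(z)|\lesssim\delta(z)^{\gamma/2},\qquad|\Delta^2_hg(z)|\lesssim\delta(z)^\gamma .
\]
\end{lemma}

\begin{proof}
Let $f_k:=\de g/\de\overline z_k$ on $D\cap U$, and $f_k:=0$ elsewhere. The integral of $|f_k|$ over any ball of radius $r$ is $O(r^{2N-1+\gamma})$. Let $\Gamma$ be the fundamental solution of the Laplacian on $\C^N$, and put
\[
T:=4\sum_k\frac{\de\Gamma}{\de z_k}*f_k .
\]
The kernels are homogeneous of degree $1-2N$. Summing over dyadic shells, we see that $T$ is bounded. In a first or second difference of $T$ at $z$ with increment $h$, the ball of center $z$ and radius $2\|h\|$ contributes $O(\|h\|^\gamma)$. A dyadic shell of radius $r\geq2\|h\|$ contributes $O(\|h\|r^{\gamma-1})$ to the first difference and $O(\|h\|^2r^{\gamma-2})$ to the second. Since the $f_k$ have bounded support,
\begin{equation}\label{eq:T}
|T(z+h)-T(z)|\lesssim\|h\|^{\gamma/2},\qquad|\Delta_h^2T(z)|\lesssim\|h\|^\gamma .
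\end{equation}

By Weyl's lemma, $P:=g-T$ is harmonic on $D\cap U$. It suffices to show that
\begin{equation}\label{eq:P}
\|\nabla^2P\|\lesssim\delta^{\gamma-2}\qquad\text{near }\xi_0 .
\end{equation}
Indeed, integration along normals then shows that $\|\nabla P\|\lesssim\delta^{\gamma/2-1}$ and that $P$ is bounded. Together with \eqref{eq:T} and \eqref{eq:P}, this gives the lemma.

Extend the boundary values of $\Im g$ to a bounded function on $\C^N$ with the same H\"older exponent, and subtract $\Im T$. We obtain a bounded continuous function $\varphi$ which equals $\Im P$ on $\de D\cap U$ and satisfies $|\Delta^2_h\varphi|\lesssim\|h\|^\gamma$. Put $\varphi_r:=\varphi*\chi_r$ for $0<r\leq1$. Since $\chi$ is even,
\[
|\varphi-\varphi_r|\lesssim r^\gamma,\qquad\|\nabla^2\varphi_r\|\lesssim r^{\gamma-2}.
\]
By interpolation, $\varphi_{r/2}-\varphi_r$ has $C^{1,1/2}$ norm $O(r^{\gamma-3/2})$. Summing over dyadic scales, we get the same bound for $\varphi_r$.

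Let $H\varphi$ denote the solution of the Dirichlet problem on $D$ with data $\varphi$. We use the Schauder estimate $\|H\varphi_r\|_{C^{1,1/2}(\overline D)}\lesssim\|\varphi_r\|_{C^{1,1/2}(\overline D)}$, which holds on bounded domains with $C^{1,1/2}$ boundary \cite[Theorems 8.33 and 8.34]{GT}. Take $r=\delta(z)$ and write $H\varphi=H(\varphi-\varphi_r)+H\varphi_r$. The maximum principle and the interior estimates for harmonic functions give
\[
\|\nabla^2H\varphi(z)\|\lesssim r^{-2}r^\gamma+r^{-1/2}r^{\gamma-3/2}\lesssim\delta(z)^{\gamma-2}.
\]
The harmonic function $\Im P-H\varphi$ vanishes continuously on $\de D\cap U$. By the exterior ball barrier it is $O(\delta)$ near $\xi_0$, so its second derivatives are $O(\delta^{-1})$. Hence $\|\nabla^2\Im P\|\lesssim\delta^{\gamma-2}$.

Finally, let $r=\delta(z)/2$. By the mean value property and \eqref{eq:T},
\[
\nabla\frac{\de P}{\de\overline z_k}(z)=(f_k*\nabla\chi_r)(z)-\nabla\frac{\de(T*\chi_r)}{\de\overline z_k}(z)=O(r^{\gamma-2}).
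\]
Now $\debar\,\Re P=\debar P-i\,\debar\,\Im P$, and $\debar$ determines the full gradient of a real function. This proves \eqref{eq:P}.
\end{proof}

The second lemma says that a holomorphic vector field is controlled by its normal component. It accounts for the loss of half a derivative in the Main Theorem.

\begin{lemma}\label{lem:component}
Let $t$ be small, let $z=A_{\xi,t}(o)$, and let $Y$ be a holomorphic vector field on a neighborhood of $A_{\xi,t}(K)$. If $|\de\rho(Y)|\leq S$ on $A_{\xi,t}(K)$, then
\[
\|Y(z)\|\lesssim S\,t^{-1/2},\qquad|\dv Y(z)|\lesssim S\,t^{-1},
\]
with constants independent of $Y$, $S$, $\xi$ and $t$.
\end{lemma}

\begin{proof}
Use coordinates $x=(x_1,\dots,x_N)=(u,w)$. Put $\widetilde Y:=A_{\xi,t}^*Y$ and $\mu:=\de\rho_{\xi,t}(\widetilde Y)$, so that $|\mu|\leq S/t$ on $K$. Let $M$ be the matrix whose first row is $(\de\rho_{\xi,t}/\de x_k)_k$ and whose $l$-th row, for $l\geq2$, is $(\de^2\rho_{\xi,t}/\de x_k\de\overline x_l)_k$. Since $\widetilde Y$ is holomorphic,
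\[
M\widetilde Y=\Big(\mu,\frac{\de\mu}{\de\overline x_2},\dots,\frac{\de\mu}{\de\overline x_N}\Big).
\]
Let $M_0:=\operatorname{diag}(1/2,-1,\dots,-1)$, so that $\|M_0^{-1}\|=2$. By \eqref{eq:conv}, $\|M-M_0\|\leq1/8$ on $K$ when $t$ is small.

Let $d(x)$ be the distance from $x$ to $\de K$, and put $\Theta:=\sup_Kd\,\|\widetilde Y\|<\infty$. For $x$ in the interior of $K$ and $r=d(x)/2$, the mean value property gives
\[
M_0\widetilde Y(x)=\big((M\widetilde Y)*\chi_r\big)(x)+\big(((M_0-M)\widetilde Y)*\chi_r\big)(x).
\]
After an integration by parts, the first term is $O(S/(tr))$. The second has norm at most $\Theta/(4d(x))$. Hence $\Theta\leq CS/t+\Theta/2$, that is, $\Theta\lesssim S/t$.

By the Cauchy estimates, $\widetilde Y$ and its first derivatives are $O(S/t)$ at $o$. The first assertion follows because $\|dA_{\xi,t}(o)\|\lesssim\sqrt t$. The second follows because $A_{\xi,t}$ has constant Jacobian, so that $\dv Y(z)=\dv\widetilde Y(o)$.
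\end{proof}

\end{document}
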